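\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ol}{\overline}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
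\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Torsion zero-cycles on CM surfaces]{Finiteness of torsion zero-cycles for surfaces of maximal Picard number with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this article is the finiteness of the torsion in the Chow group $\CH_0(X)$ of a smooth projective surface $X$ over a number field or a local field. For geometric genus $p_g=0$, finiteness over number fields is due to Colliot-Th\'el\`ene and Raskind \cite{CR} and Salberger \cite{Sa}. For $p_g>0$, the problem is to find enough elements of $\CH^2(X,1)$ and to control their $p$-adic regulators. Using the elements of Mildenhall \cite{Mi} and Flach \cite{Fl2}, Langer and Saito \cite{LS} proved that the \textit{$p$-primary} torsion is finite, for almost all $p$, on the self-product of a semistable elliptic curve over $\Q$. There are similar results for CM elliptic curves and for two K3 surfaces \cite{LR} \cite{La} \cite{Ot}. Over local fields, Spiess \cite{Sp} treated the torsion prime to the residue characteristic on products of two elliptic curves with good reduction, and Asakura and Sato \cite{ASa} gave a K3 surface with finite torsion. All of these surfaces have $p_g=1$. On the other hand, Asakura and Saito \cite{AS} found surfaces of general type over local fields with infinite torsion.

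We consider surfaces of maximal Picard number which are dominated by a product of curves with CM Jacobians. The main theorems give finiteness for such surfaces over local fields, apart from one exceptional type of reduction (Theorem \ref{thm: local}), and for an explicit infinite family over $\Q$ (Theorem \ref{thm: global}). For example, let $N\geq 11$ be a prime and let $X$ be a smooth projective model of
$$
	t^N=xy(1-x)^2(1-y)^2.
$$
This is a surface of general type with $p_g=(N-1)/2$, whose transcendental Hodge structure is irreducible. We prove that the \textit{whole} torsion subgroup of $\CH_0(X)$ is finite over every finite extension of every $\Q_\ell$, and also over $\Q$ if $N\equiv 3 \bmod 4$. To our knowledge, these are the first finiteness results for surfaces whose transcendental cohomology has an irreducible constituent with $h^{2,0}>1$.

\section{The finiteness conjecture}\label{section: conjecture}

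By a local field we mean a finite extension of $\Q_\ell$. The letter $p$ denotes any prime, possibly equal to $\ell$. Let $k$ be a number field or a local field, with absolute Galois group $G_k$. For a smooth projective geometrically connected variety $Z$ over $k$, we let $\ol Z:=Z\otimes_k\ol k$ and $V_p(Z):=H^2_{\et}(\ol Z,\Q_p(2))$. The varieties considered below satisfy $H^3_{\et}(\ol Z,\Q_p(2))^{G_k}=0$, so that we have the $p$-adic regulator map
$$
	r_p:\CH^2(Z,1)\otimes\Q_p\rightarrow H^1(k,V_p(Z)).
$$
It commutes with algebraic correspondences, base change and norms.

We denote by $H^1_f\subset H^1_g$ the subspaces of Bloch and Kato \cite{BK}. If $k$ is local and $p\neq\ell$, then $H^1_f$ is the unramified subspace and $H^1_g=H^1$. For a representation $V$ over a local field, de Rham if $p=\ell$, local duality gives
\begin{equation}\label{eq: g mod f}
	\dim H^1_g(k,V)/H^1_f(k,V)=
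	\begin{cases}
		\dim V^*(1)^{G_k} & p\neq\ell\\
		\dim D_{\cris}(V^*(1))^{\varphi=1} & p=\ell.
	\end{cases}
\end{equation}
Over a number field, we only consider classes which are unramified almost everywhere, and $H^1_f$ and $H^1_g$ are defined by the local conditions at all finite places.

\begin{conjecture}\label{conj: main}
	Let $X$ be a smooth projective surface over a number field $k$. Then the image of $r_p$ is $H^1_g(k,V_p(X))$ for every $p$, and $\CH_0(X)_{\tors}$ is finite.
\end{conjecture}

The first assertion is a case of \cite{BK} Conjecture 5.3, and the second would follow from the conjectured finite generation of Chow groups. Asakura and Sato ask in the introduction of \cite{ASa} whether the torsion remains finite over the non-archimedean completions of $k$.

The two assertions are linked by the exact sequence
\begin{equation}\label{eq: coefficients}
	0\rightarrow\CH^2(Z,1)/p^n\rightarrow H^3_{\mot}(Z,\Z/p^n(2))\rightarrow\CH^2(Z)[p^n]\rightarrow0,
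\end{equation}
whose middle term injects into $H^3_{\et}(Z,\Z/p^n(2))$ by Merkurjev and Suslin \cite{MS}. For $k$ local, we let $I_p(Z)$ be the image of $\bigl(\varprojlim_n H^3_{\mot}(Z,\Z/p^n(2))\bigr)\otimes\Q$ in $H^1(k,V_p(Z))$. It contains the image of $r_p$ and is functorial for correspondences. If $Z$ has a smooth projective model $\cZ$ over $\cO_k$ with special fiber $Z_s$, then we denote by
$$
	\partial:\CH^2(Z,1)\rightarrow\Pic(Z_s)
$$
the boundary map of the localization sequence. Its target is finitely generated.

\begin{lemma}\label{lem: good reduction}
	Let $k$ be local, and assume that $Z$ has such a model. Let $z\in\CH^2(Z,1)\otimes\Q_p$.
	\begin{enumerate}
		\item If $r_p(z)=0$, then $\partial z=0$.
		\item If $\partial z=0$, then $r_p(z)\in H^1_f(k,V_p(Z))$.
		\item We have $I_p(Z)\subset H^1_g(k,V_p(Z))$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	By weights and local duality, we have $H^3_{\et}(Z,\Q_p(2))=H^1(k,V_p(Z))$. In (1), we may therefore multiply $z$ by a power of $p$ so that it lies in $\CH^2(Z,1)\otimes\Z_p$ and has class zero in $H^3_{\et}(Z,\Z_p(2))$. By \eqref{eq: coefficients} it is then divisible by every $p^n$, hence $\partial z=0$.

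	For $p\neq\ell$, (3) is trivial, and (2) holds since the class of $z$ extends to $\cZ$. Let $p=\ell$. Then (2) is the theorem of Nizio\l{} \cite{Ni}. For (3), let $j:Z\hookrightarrow\cZ$. By localization and \cite{Ge} Corollary 4.4, the Zariski direct image of the motivic complex $\Z/p^n(2)$ is concentrated in degrees $\leq2$. Hence the map from $H^3_{\mot}$ to $H^3_{\et}$ factors through $H^3_{\et}(\cZ,\tau_{\leq2}Rj_*\mu_{p^n}^{\otimes2})$. The inverse limit of these groups maps into $H^1_g$, by the theorem of Langer and Nekov\'a\v r on syntomic cohomology (see \cite{SS2} \S2.2). For $p<5$, one uses the remark closing that subsection and Tsuji's comparison up to a bounded power of $p$ (\cite{Ts} Theorem 3.3.2).
\end{proof}

\begin{lemma}\label{lem: criterion}
	Let $X$ be a surface over a local field $k$ whose Albanese variety has potentially good reduction. If the image of $r_p$ is $I_p(X)$ for every $p$, then $\CH_0(X)_{\tors}$ is finite.
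\end{lemma}

\begin{proof}
	We again have $H^3_{\et}(X,\Q_p(2))=H^1(k,V_p(X))$. In the direct limit of \eqref{eq: coefficients}, the first two terms are cofinitely generated, and by assumption they have the same corank. Hence the $p$-primary torsion is finite for each $p$. For a variety with a strictly semistable model, the group of zero-cycle classes of degree zero is $p$-divisible for almost all $p$ by \cite{SS1}. The same then holds for $X$, by an alteration \cite{dJ} and a norm argument. For such $p$ the $p$-primary torsion is finite and divisible, hence zero.
\end{proof}

\section{Construction of the motivic classes}\label{section: classes}

Let $A$ be an abelian variety of dimension $g$ over $k$, and let $E\subset\End^0(\ol A)$ be a CM field of degree $2g$ with maximal real subfield $E^+$. We assume that $G_k$ preserves $E$ and acts trivially on $E^+$. An endomorphism $u$ is \textit{antilinear} if $u\alpha=\ol\alpha u$ for all $\alpha\in E$. We let
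$$
	W=W_p(A):=\{u\in\End(T_pA\otimes\Q) : u\text{ is antilinear}\}.
$$
This representation of $G_k$ is free of rank one over $E\otimes\Q_p$, and the trace pairing gives $W^*\cong W$.

We let $B:=A^\vee\times A$, so that $\End(T_pA\otimes\Q)(1)$ is a K\"unneth component of $V_p(B)$. The subspace $W(1)$ is a sum of weight spaces for $E^\times\times E^\times$, and is defined over $\Q$. Hence the projector $\varepsilon$ onto $W(1)$ is given by a Galois invariant $\Q$-linear sum of pull-backs by endomorphisms of $\ol B$ in $E\times E$. We let
$$
	M(k):=\varepsilon\bigl(\CH^2(B,1)\otimes\Q\bigr).
$$
Then $r_p$ maps $M(k)$ to $H^1(k,W(1))$. At a place of good reduction, $\partial$ maps $M(k)$ to the antilinear elements of $\End^0(A_s)$. If $\alpha\in E$ is an endomorphism defined over $k$, then pull-back by $1\times\alpha$ preserves $M(k)$, and it composes regulators and boundaries with $\alpha$.

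Suppose now that the base field is a totally real field $F$, and that the field of definition of $E$ is a CM quadratic extension $K$ of $F$. Let $c$ be the generator of $\Gal(K/F)$. We denote by $\psi:\A_K^\times\rightarrow E^\times$ the character associated to $A_K$ in \cite{ST} \S7. It has open kernel, restricts to the reflex norm on $K^\times$, and satisfies $\psi\circ c=\ol\psi$.

\begin{definition}
	In this situation, we say that $A/F$ is \textit{admissible} if $F\neq\Q$ and there is a finite place $v_0$ of $F$, non-split in $K$, such that $\psi_{v_0}\neq\psi_{v_0}\circ c$. We denote by $\cP$ the set of finite places of $F$ which are inert in $K$ and at which $A$ has good reduction.
\end{definition}

Assume for the rest of this section that $A/F$ is admissible. We fix a polarization $\lambda:A\rightarrow A^\vee$ over $F$ compatible with $E$. The Weil pairing shows that the determinant of $T_pA\otimes\Q$ over $E^+\otimes\Q_p$ is the cyclotomic character. We fix $w\in\cP$, with residue field of order $q$, and let $\pi_w$ be the Frobenius endomorphism of the reduction $A_w$. It is antilinear, so its trace over $E^+$ is zero, and we have
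\begin{equation}\label{eq: Frobenius}
	q\pi_w^{-1}=-\pi_w.
\end{equation}
The antilinear endomorphisms over the algebraic closure form the line $E\pi_w$, and those commuting with $\pi_w$ form $E^+\pi_w$.

Our aim is to show that $\pi_w$ is a boundary. Mildenhall and Flach work on modular curves, and use the Hecke correspondence together with the unit $\Delta(z)/\Delta(qz)$. We follow their use of the Hecke correspondence, but on a compact Shimura curve, where there are no such units. We use instead the isomorphism between the two pull-backs of the canonical bundle. For another construction of Flach classes, on Shimura curves over $\Q$, see Wang \cite{Wa}.

\begin{lemma}\label{lem: parametrization}
	There exist a compact quaternionic Shimura curve $S=S_U$ over $F$, with $U=\prod U_v$ sufficiently small and $U_w=\mathrm{GL}_2(\cO_w)$, and a morphism $f:S\rightarrow A$ with the following properties.
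	\begin{enumerate}
		\item It is non-constant on some geometric component of $S$.
		\item It is invariant under the central automorphisms of $S$.
		\item The sum of its values on a canonical divisor of any geometric component is zero.
	\end{enumerate}
\end{lemma}

\begin{proof}
	The automorphic induction $\Pi$ of $\psi$ is a Hilbert cusp form of parallel weight two and trivial central character. It is unramified at $w$ and supercuspidal at $v_0$. Hence it transfers to the quaternion algebra which is split at exactly one real place and at all finite places other than possibly $v_0$. For $U$ small, $\Pi$ contributes to $H^1(\ol S)$ by \cite{Ca2}. By Faltings' theorem, there is a non-zero homomorphism $\Jac(S)\rightarrow A$ invariant under the center. We compose it with $x\mapsto(\deg\kappa)x-\kappa$, where $\kappa$ is the canonical class of the component containing $x$.
\end{proof}

Let $s_1,s_2:Y\rightarrow S$ be the finite \'etale maps defining the Hecke correspondence at $w$. We use the following facts on integral models, which rest on the work of Carayol \cite{Ca1} and on the \v Cerednik--Drinfeld uniformization (see \cite{YZ} \S4). The curve $S$ has a normal projective model $\cS$ over $\cO_F$, with a $\Q$-line bundle $\cK$ extending $\Omega^1_S$, such that:
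\begin{enumerate}
	\item[(a)] Over $\cO_F[1/w]$, both $s_i$ extend to finite maps from a normal model of $Y$, and the isomorphism $s_1^*\Omega^1_S\cong\Omega^1_Y\cong s_2^*\Omega^1_S$ extends to $s_1^*\cK\cong s_2^*\cK$.
	\item[(b)] Over $\cO_w$, the model $\cS$ is smooth and $\cK$ is its relative canonical bundle. The cycle $(s_1,s_2)_*[Y]$ specializes to the sum of the graph of Frobenius and its transpose, each composed with a central automorphism.
\end{enumerate}

\begin{lemma}\label{lem: Hecke}
	The morphisms $x\mapsto\sum_{s_1(y)=x}f(s_2(y))$ and $x\mapsto\sum_{s_2(y)=x}f(s_1(y))$ are torsion in the group of morphisms from $S$ to $A$.
\end{lemma}

\begin{proof}
	By (b) and \eqref{eq: Frobenius}, each reduces at $w$ to $(\pi_w+q\pi_w^{-1})f=0$. Hence each induces the zero homomorphism on $\Jac(S)$, and is constant on the geometric components. Since the $s_i$ are \'etale, $s_{2*}s_1^*$ and $s_{1*}s_2^*$ take canonical classes of components to sums of such classes. By Lemma \ref{lem: parametrization} (3), the constants are killed by $\deg\kappa\neq0$.
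\end{proof}

\begin{theorem}\label{thm: classes}
	For each $w\in\cP$, there exists a $\Q$-subspace $M_w\subset M(F)$ with the following properties.
	\begin{enumerate}
		\item The boundary at $w$ is an isomorphism $M_w\cong E^+\pi_w$.
		\item For a finite place $v\neq w$ and any $p$, the localization of $r_p(M_w)$ lies in $H^1_f(F_v,W(1))$. If $A$ has good reduction at $v$, then the boundary of $M_w$ at $v$ is zero.
	\end{enumerate}
\end{theorem}

\begin{proof}
	Let $\cY$ be the normalization in $Y$ of the closure of $(s_1,s_2)(Y)$ in $\cS\times\cS$. The isomorphism on the generic fiber is a rational section of $s_1^*\cK\otimes s_2^*\cK^{-1}$ on $\cY$. By (a), its divisor $R$ is supported above $w$.

	Let $S_j$ be the connected components of the fiber of $\cS$ at $w$. By (b), the fiber of $\cY$ at $w$ consists of components $Z_j$ and $Z_j'$ of multiplicity one. Here $s_1$ maps $Z_j$ birationally to $S_j$, and $s_2$ is given on $Z_j$ by Frobenius followed by a central automorphism. On $Z'_j$ the roles of $s_1$ and $s_2$ are exchanged. At the generic point of $Z_j$, the scheme $\cY$ is smooth over $\cO_w$, the map $s_1$ is \'etale, and $ds_2$ vanishes modulo $w$. Therefore
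	\begin{equation}\label{eq: R}
		R=\sum_j(d_jZ_j-d'_jZ'_j),\qquad d_j,d_j'>0.
	\end{equation}

	Since $A$ has potentially good reduction, we may choose a finite extension $L/F$ in which $w$ splits completely and over which $A$ extends to an abelian scheme $\cA/\cO_L$. We let $\cB:=\cA^\vee\times\cA$. Let $\cS'$ be the closure of the graph of $f$ in $\cS_{\cO_L}\times\cA$, and let $\cY'$ be the closure of the graph of $(fs_1,fs_2)$ in $\cY_{\cO_L}\times\cA\times\cA$. We then have morphisms $s_i:\cY'\rightarrow\cS'$ and $f:\cS'\rightarrow\cA$. Nothing has changed above $w$, since $f$ extends there by the N\'eron property.

	Let $\cL_1$ and $\cL_2$ be the pull-backs to $\cS'\times\cB$ of the Poincar\'e bundle on $\cA\times\cA^\vee$ by the maps sending $(x,b,a)$ to $(f(x),b)$ and to $(a,\lambda f(x))$. For a class $y$ of cycles of dimension one on the arithmetic surface $\cY'$, we let
	$$
		\theta(y):=\mathrm{pr}_{\cB*}\bigl(c_1(s_1^*\cL_1)\,c_1(s_2^*\cL_2)\cap(y\times\cB)\bigr)\in\CH^2(\cB)\otimes\Q.
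	$$
	We claim that $\theta(R)=0$. Consider the Weil divisor class
	$$
		\eta:=(s_1\times1)_*\bigl(c_1(s_2^*\cL_2)\cap[\cY'\times\cB]\bigr)
	$$
	on $\cS'\times\cB$, with $\Q$-coefficients. It vanishes above the generic points of $\cS'$ by Lemma \ref{lem: Hecke}. Since $\cB$ has geometrically integral fibers, $\eta$ is the pull-back of a divisor class on $\cS'$. Restricting to the zero section of $\cB$, on which $\cL_2$ is trivial, we see that this class is zero. Hence $\eta=0$, and the projection formula gives $\theta(c_1(s_1^*\cK)\cap[\cY'])=0$. The same argument applies to $s_2^*\cK$, which proves the claim.

	On the other hand, $\theta(R)$ is represented by divisors on the fibers of $\cB$ above $w$, which we now calculate. Let $\Gamma$ be a smooth projective curve over the residue field, with maps $a:\Gamma\rightarrow A_w$ and $b:\Gamma\rightarrow A_w^\vee$. The classes of the two Poincar\'e bundles lie in $H^1(\Gamma)\otimes H^1(A_w^\vee)$ and $H^1(\Gamma)\otimes H^1(A_w)$. Hence their product pushes forward, up to a universal sign, to the divisor class of the endomorphism $a_*b^*$ of $A_w$.

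	Let $f_j:=f|_{S_j}$ and $\delta_j:=f_{j*}f_j^*\lambda\in\End(A_w)$. For $Z_j$ we have $(a,b)=(f_j,\lambda\pi_wf_j)$, which gives $\delta_jq\pi_w^{-1}=-\pi_w\delta_j$. For $Z_j'$ we have $(a,b)=(\pi_wf_j,\lambda f_j)$, which gives $\pi_w\delta_j$. By \eqref{eq: R}, the divisor on each fiber above $w$ has class
	$$
		u=\pm\,\pi_w\sum_j(d_j+d'_j)\delta_j.
	$$
	Up to a non-zero universal factor, $\tr\delta_j$ is the degree on $S_j$ of the pull-back of the ample class given by $\lambda$. These degrees are non-negative, and are not all zero by Lemma \ref{lem: parametrization} (1). Hence $\tr(\pi_w^{-1}u)\neq0$. This trace depends only on the antilinear part of $u$, so $\varepsilon u$ is a non-zero element of $E^+\pi_w$.

	Since $\theta(R)=0$, the localization sequence
	$$
		\CH^2(B_L,1)\rightarrow\bigoplus_v\Pic(\cB_v)\rightarrow\CH^2(\cB)
	$$
	gives an element of $\CH^2(B_L,1)\otimes\Q$ with boundary $u$ at the places above $w$ and zero elsewhere. We take its norm to $F$ and apply $\varepsilon$. We let $M_w$ be the span of the pull-backs of the resulting class by $1\times\alpha$, where $\alpha$ runs through endomorphisms forming a basis of $E^+$. Then (1) is clear, and (2) follows from Lemma \ref{lem: good reduction} (2), since corestriction preserves $H^1_f$.
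\end{proof}

\section{Motivic classes and Selmer groups}

We now show that the classes of Theorem \ref{thm: classes} span the local Bloch--Kato groups. Let $A/F$ be admissible. For $v\nmid p$ we have $H^1_f(F_v,W(1))=0$, since $W(1)$ has potentially good reduction and weight $-2$.

For $w\in\cP$, we let $C_w\subset H^1_g(F,W(1))$ be the $\Q_p$-span of $r_p(M_w)$. By Lemma \ref{lem: good reduction} (1), it has dimension $g$ and injects into $H^1(F_w,W(1))$. The antilinear endomorphisms commuting with $\pi_w$ form a space of dimension $g$ in the \'etale and the crystalline realizations. Hence \eqref{eq: g mod f} gives
\begin{equation}\label{eq: inert}
	\dim H^1_g(F_w,W(1))/H^1_f(F_w,W(1))\leq g.
\end{equation}
In particular, $C_w\cong H^1(F_w,W(1))$ if $w\nmid p$. We denote by $W^\circ\subset W$ the lattice of antilinear endomorphisms of $T_pA$.

\begin{lemma}\label{lem: Chebotarev}
	A class in $H^1(F,W)$ which is trivial at almost all $w\in\cP$ is zero. For almost all $p$, the same holds for $H^1(F,W^\circ/p)$.
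\end{lemma}

\begin{proof}
	After extending scalars, $T_pA\otimes\Q$ is a sum of two-dimensional representations $\rho$ induced from characters of $G_K$, and $W$ is the sum of the off-diagonal summands of the $\End(\rho)$. Each $\rho$ is absolutely irreducible, since $\psi\neq\ol\psi$. The same description holds modulo $p$ for almost all $p$. To ensure irreducibility, we exclude the primes dividing a fixed non-zero value of $\psi-\ol\psi$ at a place of good reduction, and the prime below that place.

	Let $\xi$ be a cocycle with values in one such summand, satisfying the assumption. The function $\sigma\mapsto\tr(\xi(\sigma)\rho(\sigma))$ is a continuous class function. It vanishes on $G_K$, where $\rho$ is diagonal, and at the Frobenius elements of almost all $w\in\cP$, where $\xi$ is a coboundary. By Chebotarev's theorem it is zero. Thus the first order deformation of $\rho$ defined by $\xi$ has the same trace as $\rho$. It is therefore trivial (\cite{Ca3} Th\'eor\`eme 1), and $\xi$ is a coboundary.
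\end{proof}

The first part of the next proof is the argument of Flach \cite{Fl2}. For general vanishing theorems for adjoint Selmer groups, see Newton and Thorne \cite{NT}.

\begin{proposition}\label{pro: Selmer}
	We have $H^1_f(F,W(1))=0$, and the localization map
	$$
		\sum_{w\in\cP,\,w\nmid p}C_w\rightarrow\bigoplus_{v|p}H^1_f(F_v,W(1))
	$$
	is surjective.
\end{proposition}

\begin{proof}
	Let $\xi\in H^1_f(F,W)$, and let $w\in\cP$ be prime to $p$. The local pairings of $\xi$ with $C_w$ vanish away from $w$, hence also at $w$ by the reciprocity law. Since $C_w\cong H^1(F_w,W(1))$, the class $\xi$ is trivial at $w$. Lemma \ref{lem: Chebotarev} gives $H^1_f(F,W)=0$.

	Neither $W$ nor $W(1)$ has $G_F$-invariants. The Euler characteristic formula (\cite{FP} II.2.2.2) therefore reads
	$$
		\dim H^1_f(F,W)-\dim H^1_f(F,W(1))=\sum_{v|p}\dim_{\Q_p}D_{\dR,v}(W)/F^0-\sum_{v|\infty}\dim W^{G_{F_v}}.
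	$$
	The Hodge--Tate weights of $W$ are $1$ and $-1$, each with multiplicity $g$. A complex conjugation acts on the Tate module by an antilinear involution $\iota$, and its invariants in $W$ are $(E^+\otimes\Q_p)\iota$. Hence both sums equal $g[F:\Q]$, which proves the first assertion.

	Let $\Sigma\subset\cP$ be a finite set of places prime to $p$. By the first assertion, $\sum_{w\in\Sigma}C_w$ is the whole space of classes which lie in $H^1_f$ outside $\Sigma$. By Poitou--Tate duality, its cokernel in $\bigoplus_{v|p}H^1_f(F_v,W(1))$ embeds in the dual of the space of classes in $H^1(F,W)$ which are unramified outside $p$ and trivial on $\Sigma$. These spaces are finite dimensional and decrease as $\Sigma$ grows. By Lemma \ref{lem: Chebotarev}, they are zero for large $\Sigma$.
\end{proof}

We apply this to an arbitrary local field by realizing it as a completion of a totally real field. Let $A_0$ be a simple CM abelian variety over $\ol\Q_\ell$, and let $K_0\subset\ol\Q_\ell$ be its reflex field.

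\begin{definition}\label{def: exceptional}
	We say that $A_0$ is \textit{exceptional} if it has supersingular reduction, and the place of $K_0^+$ given by its inclusion in $\ol\Q_\ell$ splits in $K_0$.
\end{definition}

\begin{lemma}\label{lem: cyclic}
	If $\End^0(A_0)$ is contained in a cyclic extension of $\Q$, then $A_0$ is not exceptional.
\end{lemma}

\begin{proof}
	If the place splits, then the decomposition group of $\ell$ in the cyclic Galois group does not contain complex conjugation, which is the only involution. It therefore has odd order. By the Shimura--Taniyama formula, the slopes of the reduction have odd denominators, so none of them is $1/2$.
\end{proof}

\begin{theorem}\label{thm: local regulator}
	Assume that $A_0$ is not exceptional, and fix a model of $A_0$ over a local field. For every sufficiently large finite extension $k$ of that field and every $p$, the map
	$$
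		r_p:M(k)\otimes\Q_p\rightarrow H^1_g(k,W_p(A_0)(1))
	$$
	is surjective.
\end{theorem}

\begin{proof}
	We first construct an admissible variety. By weak approximation and Krasner's lemma, we choose a totally real field $F\neq\Q$ with $K_0^+\subset F\subset\ol\Q_\ell$. We let $K:=FK_0$, and let $v$ be the induced place of $F$. If the place of $K_0^+$ is non-split in $K_0$, then we arrange that $v$ is inert in $K$. This is also possible in the ramified case, since a ramified quadratic extension of a local field becomes unramified over its unramified quadratic twist. Fix another place $v_0$ inert in $K$.

	We extend the quadratic character of $K/F$ to a unitary character $\nu$ of $\A_K^\times/K^\times$. For a finite set of non-split places $u$, the compact group $\prod K_u^\times/F_u^\times$ embeds in $\A_K^\times/K^\times\A_F^\times$. Hence we may prescribe the extension at these places. We require that $\nu$ has the infinity type of the unitarized Hecke character of $A_0$, given by the reflex type lifted to $K$. We also require that $\nu_{v_0}\neq\nu_{v_0}\circ c$, and that $\nu_v$ is unramified if $v$ is inert.

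	The automorphic induction of $\nu$ has parallel weight two and trivial central character, and is supercuspidal at $v_0$. It gives a factor $A/F$ of the Jacobian of a Shimura curve, with multiplication by its Hecke field $E^+$, which is totally real of degree $g=\dim A$ (\cite{YZZ} \S3.2). By Faltings' theorem, the commutant $E$ of $E^+$ in $\End^0(A_K)$ is a quadratic \'etale $E^+$-algebra on which $c$ acts non-trivially. By the Hodge decomposition it has no real embedding, so it is a CM field. Thus $A/F$ is admissible, and $v\in\cP$ if $v$ is inert.

	The Hecke characters of $A$ and $A_0$ agree over a sufficiently large number field, so $\ol A$ is isogenous to a power of $A_0$. Put $E_0:=\End^0(A_0)\subset E$. A polarization identifies $W_p(A)(1)$ with the tensor square of $T_pA\otimes\Q$ over $E\otimes\Q_p$. Hence $W_p(A)\cong W_p(A_0)\otimes_{E_0}E$, by correspondences defined over a large local field. It thus suffices to prove the theorem for $A$.

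	Let $k\supset K_v$ be a local field over which $A$ has good reduction. There is a totally real extension $L/F$ which has $k$ as a completion above $v$ and in which $v_0$ splits completely. Then $A_L/L$ is admissible. If $p=\ell$, then Proposition \ref{pro: Selmer} for $L$ and Theorem \ref{thm: classes} (2) show that $H^1_f(k,W(1))$ is spanned by regulators of elements of $M(k)$ with boundary zero. If $p\neq\ell$, then this space is zero.

	Let $\pi\in E$ be the Frobenius endomorphism of the reduction of $A_k$. Frobenius acts on the antilinear endomorphisms through $\pi/\ol\pi$. If $\pi\neq\ol\pi$, then $H^1_g=H^1_f$ by \eqref{eq: g mod f}, and we are done. If $\pi=\ol\pi$, then the reduction is supersingular. Since $A_0$ is not exceptional, we have $v\in\cP$. The pull-backs of $M_v$ by $1\times\alpha$, for $\alpha\in E$, then give $2g$ elements of $M(k)$ with independent boundaries. By Lemma \ref{lem: good reduction} (1) and the previous paragraph, their regulators are independent modulo $H^1_f$. Our assertion follows, since $\dim H^1_g/H^1_f\leq\dim W=2g$.
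\end{proof}

\section{Surfaces of maximal Picard number}

For a surface $X$, we denote by $T(X)$ the orthogonal complement of $\NS(\ol X)$ in $H^2(\ol X)$. We use Betti cohomology with respect to an embedding $\ol k\hookrightarrow\C$, and write $T_p(X)$ for the $p$-adic realization. The Picard number is \textit{maximal} if it equals $h^{1,1}$, that is, if $T(X)$ has no part of type $(1,1)$.

\begin{proposition}\label{pro: decomposition}
	Assume that $\ol X$ has maximal Picard number and is dominated by a product $C_1\times C_2$ of curves with CM Jacobians. Over a finite extension of $k$, there are correspondences which induce for every $p$ a split surjection and a split injection
	$$
		\bigoplus_iW_p(A_i)(1)\twoheadrightarrow T_p(X)(2),\qquad T_p(X)(2)\hookrightarrow V_p(\Jac C_1\times\Jac C_2),
	$$
	where the $A_i$ are simple factors of $\Jac C_1$.
\end{proposition}

\begin{proof}
	Pull-back and push-forward along the dominant map make $T(X)$ a direct summand of $H^1(C_1)\otimes H^1(C_2)$. The isomorphism $H^1(C_i)\cong H^1(\Jac C_i)$ and its inverse are algebraic. This gives the injection.

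	Let $A'$ and $A''$ be simple factors of the two Jacobians, with primitive CM types $(E',\Phi')$ and $(E'',\Phi'')$. The idempotents of $E'\otimes E''$ decompose $H^1(A')\otimes H^1(A'')$ into pieces $P$, each of rank one over a field factor $E_P$. Each $P$ is an isotypic Hodge structure. Hence if $P$ maps non-trivially to $T(X)$, then it has no part of type $(1,1)$. This means that $\Phi'$ and $\Phi''$ induce the same CM type on $E_P$. A CM type is induced from a unique primitive one, so $E'=E''=E_P$ and $\Phi'=\Phi''$. Therefore $P\cong H^1(A')\otimes_{E'}H^1(A')$ through an isogeny, and a polarization identifies the $p$-adic realization of $P(2)$ with $W_p(A')(1)$. This gives the surjection. Both maps split, since all of these Galois representations are semisimple.
\end{proof}

We next describe the explicit family. Let $N\geq5$ be a prime, and let $a,b$ be integers with $N\nmid ab(a+b)$. Let $C/\Q$ be the smooth projective curve $y^N=x^a(1-x)^b$, which has genus $g=(N-1)/2$ and good reduction outside $N$. The group scheme $\mu_N$ acts on $C$ through $y$, and on $C\times C$ by $\zeta(P,Q)=(\zeta P,\zeta^{-1}Q)$. We let $X_{N,a,b}$ be the minimal resolution of the quotient. It is a model over $\Q$ of
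$$
	t^N=(xy)^a\bigl((1-x)(1-y)\bigr)^b.
$$
We let $A:=\Jac C$, $E=K:=\Q(\mu_N)$ and $F:=K^+$.

\begin{lemma}\label{lem: surface}
	Let $X=X_{N,a,b}$.
	\begin{enumerate}
		\item The surface $\ol X$ is simply connected, has maximal Picard number, and has $p_g=g$. Over $F$, a correspondence identifies $W_p(A)(1)$ with $T_p(X)(2)$.
		\item If $(a,b)=(1,2)$ and $N\geq11$, then $X$ is of general type and the Hodge structure $T(X)$ is irreducible.
	\end{enumerate}
\end{lemma}

\begin{proof}
	The fibration $X\rightarrow C/\mu_N=\mathbb{P}^1$ has a section, and its fiber over $0$ is a tree of rational curves. Hence $\ol X$ is simply connected. Its $H^2$ is spanned by the two fiber classes, the exceptional curves, and the invariants of $H^1(C)\otimes H^1(C)$. These invariants are $H^1(C)\otimes_EH^1(C)$, which has type $(2,0)+(0,2)$ and dimension $2g$. This proves (1).

	For (2), put $(a_1,a_2,a_3)=(1,2,-3)$. The nine singular points of the quotient have types $\frac1N(a_j,-a_i)$. Three have type $\frac1N(1,-1)$, with $N-1$ exceptional curves each, and two have type $\frac1N(2,-1)$, with $(N-1)/2$ each. The types $\frac1N(3,1)$ and $\frac1N(3,2)$ each occur twice. For these, subdividing the cone at the vector $\frac1N(r,s)$ leaves cones of indices $r$ and $s$, so there are at most $r+s-1$ exceptional curves. The total number $n$ of exceptional curves is thus at most $4N+10$. Noether's formula gives
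	$$
		K_X^2=6(N+1)-(N+3+n)\geq N-7>0.
	$$
	Since $p_g>0$, the surface is of general type. By \cite{KR}, the CM type of $A$ is primitive unless $(a_1,a_2,a_3)$ is proportional to the three cube roots of unity modulo $N$, which happens only for $N=7$. Hence $T(X)$ is irreducible.
\end{proof}

We let $H\subset(\Z/N)^\times=\Gal(K/\Q)$ be the CM type of $A$, and consider the condition
\begin{equation}\label{eq: condition}
	N\equiv3\bmod4\qquad\text{or}\qquad\sum_{h\in H}h^{-1}\not\equiv0\bmod N.
\end{equation}

\begin{proposition}\label{pro: global regulator}
	Assume \eqref{eq: condition}, and let $V=V_p(X_{N,a,b})$. For every $p$, the image of $r_p$ is $H^1_g(\Q,V)$, and the map
	\begin{equation}\label{eq: singular parts}
		H^1_g(\Q,V)\rightarrow\bigoplus_\ell H^1_g(\Q_\ell,V)/H^1_f(\Q_\ell,V)
	\end{equation}
	is surjective.
\end{proposition}

\begin{proof}
	The image of $r_p$ lies in $H^1_g$, by Lemma \ref{lem: good reduction} (3) and the injection of Proposition \ref{pro: decomposition}. By a norm argument, we may prove the two surjectivity assertions for each of the summands $\NS(\ol X)\otimes\Q_p(1)$ and $T_p(X)(2)$ over any finite extension. For the first summand, they follow from Kummer theory and the finiteness of the class number, using products of divisors with constants. It remains to treat $W(1)$ over $F$.

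	Let $v_0$ be the place above $N$, which ramifies in $K/F$, and let $\chi:=\psi/\ol\psi$. If $x\in K^\times$ is a unit outside $v_0$, then $\psi_{v_0}(x)=\prod_{h\in H}h^{-1}(x)$. Hence for a primitive $N$-th root of unity $\zeta$, we have
	$$
		\chi_{v_0}(\zeta-\zeta^{-1})=(-1)^g,\qquad\chi_{v_0}(\zeta)=\zeta^{2\sum h^{-1}}.
	$$
	By \eqref{eq: condition}, the character $\chi_{v_0}$ is non-trivial, so $A/F$ is admissible. For every $p$, including $p=N$, the Weil--Deligne representation of $W$ over $K_{v_0}$ is given by $\chi_{v_0}$. Hence $H^1_g=H^1_f$ at $v_0$ by \eqref{eq: g mod f}. The same equality holds at a place which splits in $K$, since the proof of Lemma \ref{lem: cyclic} shows that its Frobenius satisfies $\pi\neq\ol\pi$.

	All of the other finite places are in $\cP$. By Proposition \ref{pro: Selmer}, the map
	$$
		H^1_g(F,W(1))\rightarrow\bigoplus_{w\in\cP}H^1_g(F_w,W(1))/H^1_f(F_w,W(1))
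	$$
	is therefore injective. It takes the $g$-dimensional space $C_w$ into the summand at $w$, hence onto it by \eqref{eq: inert}. Thus it is bijective, and $H^1_g(F,W(1))=\bigoplus_wC_w$.
\end{proof}

\section{The Main Result}

We begin with the case of local fields.

\begin{theorem}\label{thm: local}
	Let $X$ be a smooth projective geometrically connected surface over a local field $k$. Assume that $\ol X$ has maximal Picard number and is dominated by a product $C_1\times C_2$ of curves with CM Jacobians, and that no simple factor of $\Jac C_1$ is exceptional. Then the image of $r_p$ is $H^1_g(k,V_p(X))$ for every $p$, and $\CH_0(X)_{\tors}$ is finite. In particular, this holds for every $X_{N,a,b}$ over every local field.
\end{theorem}

\begin{proof}
	By Lemma \ref{lem: criterion}, it suffices to prove that
	$$
		I_p(X)\subset H^1_g(k,V_p(X))\subset\operatorname{Im}r_p.
	$$
	By restriction and corestriction, we may enlarge $k$, and we assume that $\NS(\ol X)$ is generated by divisors defined over $k$. The group $H^1(k,\NS(\ol X)\otimes\Q_p(1))$ then equals its $H^1_g$, and is spanned by the regulators of products of divisors with constants. For the summand $T_p(X)(2)$, the first inclusion follows from the injection of Proposition \ref{pro: decomposition} and Lemma \ref{lem: good reduction} (3), since CM Jacobians have potentially good reduction. The second follows from the surjection of Proposition \ref{pro: decomposition} and Theorem \ref{thm: local regulator}. The last assertion follows from Lemmas \ref{lem: cyclic} and \ref{lem: surface}.
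\end{proof}

In what follows, we let $X=X_{N,a,b}$. We pass from regulators to torsion cycles over $\Q$ by the method of Langer and Saito \cite{LS}. To treat all primes at once, we need two integral statements.

\begin{proposition}\label{pro: good primes}
	The group $\CH_0(X_{\Q_\ell})$ is torsion free for almost all $\ell$.
\end{proposition}

\begin{proof}
	We may assume that $\ell\geq5$, and that $X$ has a smooth projective model $\cX$ over $\Z_\ell$ with torsion free Hodge cohomology. Let $X_s$ be the special fiber. By \eqref{eq: g mod f} and the cycle class map, we have for every $p$
	\begin{equation}\label{eq: Picard rank}
		\dim H^1_g(\Q_\ell,V_p(X))/H^1_f(\Q_\ell,V_p(X))\geq\rank\Pic(X_s).
	\end{equation}
	By Theorem \ref{thm: local} and Lemma \ref{lem: good reduction} (2), the left hand side is at most the rank of the image of $\partial$. Hence $\partial$ has finite cokernel.

	Fix $p$, and consider the subgroups
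	$$
		G:=\CH^2(X_{\Q_\ell},1)\otimes\Q_p/\Z_p\subset G':=H^3_{\mot}(X_{\Q_\ell},\Q_p/\Z_p(2))
	$$
	of $H^3_{\et}(X_{\Q_\ell},\Q_p/\Z_p(2))$. By \eqref{eq: coefficients}, we must show that $G=G'$. Both groups surject onto $\Pic(X_s)\otimes\Q_p/\Z_p$, so it suffices to compare the kernels $G_0\subset G_0'$. By localization, $G_0'$ is contained in the image $D$ of the \'etale motivic cohomology group $H^3_{\et}(\cX,\Q_p/\Z_p(2))$.

	Suppose $p\neq\ell$. Since $\ol X$ is simply connected, proper base change identifies this group with $H^1(\mathbb{F}_\ell,H^2_{\et}(\ol X,\Q_p/\Z_p(2)))$. It is zero by the Weil conjectures, so $G_0'=0$.

	Suppose $p=\ell$. By \cite{Ge} Theorem 1.3, the group is the syntomic cohomology of Fontaine and Messing. Since $\cX$ has no Hodge cohomology in odd degree, it is the cokernel of
	$$
		1-p^{-2}\varphi:F^2H^2_{\dR}(\cX)\otimes\Q_p/\Z_p\rightarrow H^2_{\dR}(\cX)\otimes\Q_p/\Z_p.
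	$$
	The map $1-p^{-2}\varphi$ is injective with $\Q_p$-coefficients, by weights. Hence $D$ is divisible, of corank at most $b_2-p_g=\dim H^1_f(\Q_p,V_p(X))$. By Theorem \ref{thm: local} and \eqref{eq: Picard rank}, the corank of $G_0$ is at least this number. Hence $G_0=G_0'=D$.
\end{proof}

We let $V=V_p(X)$ and $\Lambda=H^2_{\et}(\ol X,\Z_p(2))$. We denote by $\Sel_p\subset H^1(\Q,V/\Lambda)$ the group of classes whose localization at each $\ell$ comes from $H^1_g(\Q_\ell,V)$, and by $\Delta_p$ its quotient by the image of $H^1_g(\Q,V)$.

\begin{proposition}\label{pro: Sha}
	Assume \eqref{eq: condition}. Then $\Delta_p$ is finite for every $p$, and is zero for almost all $p$.
\end{proposition}

\begin{proof}
	A class in $\Sel_p$ is unramified at almost all $\ell$, hence trivial at almost all $\ell$ by weights. Since \eqref{eq: singular parts} is surjective, we may modify it by the image of a class in $H^1_g(\Q,V)$ so that all of its localizations come from $H^1_f$. Hence $\Delta_p$ is a quotient of the Tate--Shafarevich group of Bloch and Kato, defined here by the conditions at the finite places. This group is finite (\cite{BK} \S5).

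	For almost all $p$, the lattice $\Lambda$ is the direct sum of $\NS(\ol X)\otimes\Z_p(1)$ and a lattice which over $F$ is isomorphic to $W^\circ(1)$. We must show for each summand that every Selmer class comes from the global $H^1_g$. By corestriction, we may do this over any fixed number field whose degree is prime to $p$. For the first summand, it follows from Kummer theory. We treat $W(1)/W^\circ(1)$ over $F$, and we assume that $p\nmid2N$, so that $W^\circ$ is self-dual.

	For a finite set $\Sigma\subset\cP$ of places prime to $p$, let $\Sel_\Sigma$ be the Selmer group of $W(1)/W^\circ(1)$ defined by the image of $H^1_g$ at $\Sigma$ and above $p$, and by the image of $H^1_f$ elsewhere. Every class in question lies in $\Sel_\Sigma$ for large $\Sigma$. Let $\Sel^*_\Sigma\subset H^1(F,W/W^\circ)$ be the Selmer group defined by the images of the orthogonal complements of these subspaces. Its local condition on $\Sigma$ is zero. By Flach \cite{Fl1}, the quotients of $\Sel_\Sigma$ and $\Sel_\Sigma^*$ by their maximal divisible subgroups are dual to each other. The maximal divisible subgroup of $\Sel_\Sigma$ comes from $H^1_g(F,W(1))$. Hence it suffices to show that $\Sel^*_\Sigma=0$ for large $\Sigma$.

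	The groups $\Sel^*_\Sigma[p]$ are finite and decrease as $\Sigma$ grows. An element of their intersection lifts to a class $\xi\in H^1(F,W^\circ/p)$. For $w\in\cP$ prime to $p$, the group $G_{F_w}$ acts on $W^\circ$ through a group of order two, by \eqref{eq: Frobenius}. Thus $H^0(F_w,W/W^\circ)$ is divisible, and $H^1(F_w,W^\circ/p)$ injects into $H^1(F_w,W/W^\circ)$. It follows that $\xi$ is trivial at every such $w$. For almost all $p$, Lemma \ref{lem: Chebotarev} gives $\xi=0$.
\end{proof}

We can now prove Conjecture \ref{conj: main} for our family.

\begin{theorem}\label{thm: global}
	Let $N\geq5$ be a prime, let $N\nmid ab(a+b)$, and assume \eqref{eq: condition}. Then for the surface $X=X_{N,a,b}$ over $\Q$, the image of $r_p$ is $H^1_g(\Q,V_p(X))$ for every prime $p$, and the torsion subgroup of $\CH_0(X)$ is finite.
\end{theorem}

\begin{proof}
	The first assertion is Proposition \ref{pro: global regulator}. By Theorem \ref{thm: local} and Proposition \ref{pro: good primes}, the group $\prod_\ell\CH_0(X_{\Q_\ell})_{\tors}$ is finite. Hence it suffices to prove the finiteness of the subgroup $\Theta\subset\CH_0(X)_{\tors}$ of classes which vanish over every $\Q_\ell$.

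	Since $\ol X$ is simply connected, the Hochschild--Serre spectral sequence gives an exact sequence
	$$
		H^3(\Q,\Q_p/\Z_p(2))\rightarrow H^3_{\et}(X,\Q_p/\Z_p(2))\rightarrow H^1(\Q,V/\Lambda).
	$$
	The first group is finite, and is zero for odd $p$. By \eqref{eq: coefficients}, we may lift an element of $\Theta[p^\infty]$ to $H^3_{\mot}(X,\Q_p/\Z_p(2))$. Over each $\Q_\ell$, the lift belongs to $\CH^2(X_{\Q_\ell},1)\otimes\Q_p/\Z_p$, so its image in $H^1(\Q,V/\Lambda)$ lies in $\Sel_p$. By the first assertion, the groups $\CH^2(X,1)\otimes\Q_p/\Z_p$ and $H^1_g(\Q,V)$ have the same image in $\Sel_p$. We thus obtain a homomorphism
	$$
		\Theta[p^\infty]\rightarrow\Delta_p,
	$$
	whose kernel is a subquotient of $H^3(\Q,\Q_p/\Z_p(2))$. By Proposition \ref{pro: Sha}, the group $\Theta[p^\infty]$ is finite for every $p$ and zero for almost all $p$. Hence $\Theta$ is finite.
\end{proof}

\begin{remark}
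	Since $\CH_0$ is a birational invariant, the finiteness assertions hold for any smooth projective model. Our method does not apply when $T(X)$ has a part of type $(1,1)$, as for Fermat surfaces of large degree. In the exceptional case of Definition \ref{def: exceptional}, the proof of Theorem \ref{thm: local regulator} still shows that the regulators span $H^1_f$, but we do not know whether the antilinear endomorphisms of the reduction are boundaries.
\end{remark}

\end{document}
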